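\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fp}{\C\langle\fz\rangle}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\wt}{\widetilde}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\ltm}{lt}

\title{Algebraically closed skew fields affiliated to finite operator algebras}
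\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a fundamental theorem of algebra for matrices of non-commutative polynomials. If a square matrix $A$ over the complex free algebra is not invertible, then for every $n$ there is a tuple $X$ of $n\times n$ matrices with $\dim\ker A(X)\geq n-C\sqrt n$. There is also a tuple $\Xi$, affiliated to any prescribed von Neumann algebra of type $\mathrm{II}_1$, for which the kernel of $A(\Xi)$ has Murray--von Neumann dimension at least one. For $1\times1$ matrices, the first statement solves Makar-Limanov's problem on low rank values of non-commutative polynomials. The second extends the recent solution of the Heisenberg relation by affiliated operators to every non-constant polynomial equation.

Both results come from a skew field which is algebraically closed in a strong sense: every non-invertible square matrix of polynomials with coefficients in the skew field is singular at some point. We show that such skew fields are affiliated to every algebra of type $\mathrm{II}_1$, and that the skew fields of non-commutative meromorphic functions have extensions of this kind. Finally, every non-constant polynomial attains every affiliated operator after tensoring with the hyperfinite factor, and every $n\times n$ matrix up to an error of rank $o(n)$.
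\end{abstract}

\section{Introduction}

Throughout, $(\fM,\tau)$ is a finite von Neumann algebra together with a faithful normal tracial state, $\wt\fM$ is its algebra of affiliated operators, and $\fR$ is the hyperfinite $\mathrm{II}_1$ factor. An $\ell\times\ell$ matrix $A$ over the free algebra $\fp=\C\langle\fz_1,\dots,\fz_d\rangle$ can be evaluated at any tuple $\Xi\in\wt\fM^{d}$. The result has an \emph{analytic rank}, $\rank A(\Xi)\in[0,\ell]$, the non-normalized trace of its range projection.

The largest possible value of this rank is well understood. It is the inner rank of $A$, as follows from Linnell's work on free groups \cite{Lin}. Mai, Speicher and Yin \cite{MSY} showed that a bounded tuple attains this value for all $A$ precisely when the invariant $\Delta(\Xi)$ of Connes and Shlyakhtenko \cite{CS} is maximal. In that case $\Xi$ generates a copy of the free skew field in $\wt\fM$. Augat, Martin, Shamovich and Tornes \cite{AMST} obtained a corresponding embedding for the skew fields $\mathscr M_d(r)$ of non-commutative (NC) meromorphic functions. All of these theorems produce affiliated skew fields whose generators obey as few relations as possible.

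We study the opposite question: which relations \emph{can} affiliated operators obey? For the Heisenberg relation, $\fz_1\fz_2-\fz_2\fz_1=1$, this was asked by Kadison and Liu \cite{KL}. The trace rules out bounded solutions. Unbounded ones were found recently by Thom and Wang \cite{TW}, who showed that every element of $\wt\fM$ is a commutator when $\fM$ is of type $\mathrm{II}_1$.

The matrix counterpart of our question is a problem of Makar-Limanov: does every non-constant $f\in\fp$ take values of rank $o(n)$ on $n\times n$ matrices? Rowen and Vishne \cite{RV} give partial answers, including a positive answer for homogeneous $f$. For a non-invertible square matrix $A$, it follows from the work of Klep and Vol\v ci\v c \cite{KV} that $A(X)$ has some kernel for some matrix tuple $X$. Direct sums then give kernels of dimension about $cn$, for some $c>0$ depending on $A$. Our first main result shows that one can always take $c=1$.

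\begin{thm*}[Theorem \ref{main1}]
Let $A\in\fp^{\ell\times\ell}$ and let $\fM$ be of type $\mathrm{II}_1$. The following are equivalent.
\begin{itemize}
\item[(i)] $A$ is not invertible over $\fp$.
\item[(ii)] There is $\Xi\in\wt\fM^d$ with $\rank A(\Xi)\leq\ell-1$.
\item[(iii)] There is $C>0$ such that for every $n$, some $X\in(\C^{n\times n})^d$ satisfies $\dim\ker A(X)\geq n-C\sqrt n$.
\end{itemize}
\end{thm*}

In particular, every non-constant NC polynomial has a zero in $\wt\fM^d$ and takes values of rank $O(\sqrt n)$ on $n\times n$ matrices. The example $A=\fz_1\oplus I$ shows that $\ell-1$ is optimal. The Heisenberg relation shows that $\Xi$ cannot be taken bounded and that (iii) needs an error term.

Behind this theorem is a skew field. If $\sA$ is a skew field with centre $Z$, let $\sA\langle\fz\rangle=\sA*_ZZ\langle\fz\rangle$ be the ring of NC polynomials with coefficients in $\sA$. We call $\sA$ \emph{matricially closed} if, for every $d$, every non-invertible square matrix over $\sA\langle\fz\rangle$ is singular at some point of $\sA^d$. For $1\times1$ matrices this is the property of the algebraically closed skew field of Makar-Limanov \cite{ML}. For the matrices $B-\fz_1I$ it says that every square matrix $B$ has a \emph{singular eigenvalue}, another notion of algebraic closedness, studied by Cohn \cite[Chapter 8]{Cohn}; see also \cite{Koles}. To our knowledge, no matricially closed skew field was previously known.

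\begin{thm*}[Theorem \ref{main2}]
Let $k\subseteq\C$ be a countable field and let $\fM$ be of type $\mathrm{II}_1$. Then $\wt\fM$ has a unital $k$-subalgebra which is a matricially closed skew field.
\end{thm*}

The right-hand side of a polynomial equation can also be prescribed.

\begin{thm*}[Theorems \ref{values1} and \ref{values2}]
Let $f\in\fp$ be non-constant. Then
\[
\max_{T\in\C^{n\times n}}\ \min_{X\in(\C^{n\times n})^d}\rank\,(f(X)-T)=o(n).
\]
Moreover, for every $T\in\wt\fM$ the equation $f(\Xi)=T\otimes1$ has a solution affiliated to $\fM\vt\fR$.
\end{thm*}

The idea of solving an NC equation by Newton's method, in series of pseudo-differential type, is due to Makar-Limanov \cite{ML}. We add two things to it. First, we work with a central deformation parameter and keep the denominators of the exponents bounded. This allows the solutions to be truncated to matrices and summed to operators. Second, we attach a Newton polygon to the Dieudonn\'e determinant of a matrix. This uses a version of the regularity theorem of Sato and Kashiwara \cite{SK}, which we prove below. The passage to affiliated operators uses \cite{TW}. Our argument requires characteristic zero, and we do not know whether $\sqrt n$ can be replaced by a constant.

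\subsection{Reader's guide}
Section \ref{sec:back} collects the results that we quote. Section \ref{sec:puiseux} introduces the skew fields of Puiseux series and their determinants. In Section \ref{sec:newton} we prove that these skew fields are matricially closed. Section \ref{sec:models} represents them by matrices and by operators, which gives the first two theorems. The third is proved in Section \ref{sec:values}. In Section \ref{sec:mero} we embed $\mathscr M_d(r)$ in a matricially closed skew field.

\section{Background}\label{sec:back}

\subsection{Affiliated operators}
For $x\in\wt\fM$ put $|x|_0=\inf_p\,(\|xp\|+\tau(1-p))$, where $p$ ranges over the projections of $\fM$. This quantity is subadditive, satisfies $|x|_0\leq\rank x$, and defines the measure topology. In this topology $\wt\fM$ is a complete topological algebra \cite{Nel}. Every element has a partial inverse, and an element is invertible if and only if its rank is one. Every algebra of type $\mathrm{II}_1$ contains a unital copy of $\fR$.

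Let $\W=\C\langle P,Q\rangle/(PQ-QP-1)$ be the Weyl algebra. By \cite[Corollary C]{TW}, the identity is a commutator in $\wt\fR$. We therefore regard $\W$ as a unital subalgebra of $\wt\fR$.

\subsection{Matrices over skew fields}\label{ss:skew}
Let $\sE$ be a skew field. The Dieudonn\'e determinant is a homomorphism $\mathrm{GL}_\ell(\sE)\to\sE^\times/[\sE^\times,\sE^\times]$. It is trivial on elementary matrices, and it sends a triangular matrix to the product of its diagonal entries.

A \emph{linear pencil} over $\sE$ is an expression
\[
L(\fz)=L(0)-\Lambda(\fz),\qquad \Lambda(\fz)=\sum_iB_i\,\fz_{j_i}C_i,
\]
with finitely many coefficients $L(0),B_i,C_i\in\sE^{\ell\times\ell}$. We use the following facts.
\begin{itemize}
\item[(F1)] (Higman's linearization, see \cite{Cohn,Cohn2}.) For every square matrix $A$ over $\sE\langle\fz\rangle$ there are a linear pencil $L$ and invertible matrices $U,V$ over $\sE\langle\fz\rangle$ with $A\oplus I=ULV$.
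\item[(F2)] A pencil is invertible over $\sE\langle\fz\rangle$ if and only if $L(0)$ is invertible and $T=L(0)^{-1}\Lambda$ is nilpotent. Indeed, an inverse of $I-T$ must have $T^m$ as its component of degree $m$.
\item[(F3)] (Amitsur \cite{Am}.) If $\sE$ is infinite-dimensional over its centre, then no non-zero element of $\sE\langle\fz\rangle$ vanishes on all of $\sE^d$.
\end{itemize}
Suppose that $k$ is a central subfield of $\sE$. Then $k\langle\fz\rangle\subseteq\sE\langle\fz\rangle$, and by (F1) and (F2) a non-invertible square matrix over $k\langle\fz\rangle$ remains non-invertible over $\sE\langle\fz\rangle$.

\subsection{Differential fields}
By a \emph{differential ring} we mean a commutative $\Q$-algebra with two commuting derivations $\partial_1,\partial_2$. The basic example is $k(u,v)$, for a field $k$ of characteristic zero, with $\partial_1=\partial/\partial u$ and $\partial_2=\partial/\partial v$.

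For a differential field $K$ and $y=(y_1,\dots,y_d)$, let $K\{y\}$ be the polynomial ring over $K$ in the indeterminates $\partial_1^a\partial_2^by_j$. It is a differential ring and a unique factorization domain. We grade it by giving each of these indeterminates degree one, and we denote its field of fractions by $K^\sharp$. For $\lambda\in\Q^\times$ and $a\in K^d$, the substitution $y\mapsto a+\lambda y$ is a differential automorphism of $K^\sharp$ over $K$.

By the theorem of Ritt and Kolchin on the general solution \cite[Chapter IV, Section 6]{Kol}, every irreducible element of $K\{y\}$ lies in a proper prime differential ideal. Hence every $\Phi\in K\{y\}\setminus K$ has a zero in a differential field extension of $K$. Call $K$ \emph{closed} if, for every $d$, every such $\Phi$ has a zero in $K^d$. By adjoining zeros repeatedly, we see that every differential field has a closed extension. The extension can be taken countable if the field is countable.

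\section{Skew fields of Puiseux series}\label{sec:puiseux}

Let $R$ be a differential ring and $e\in\N$. Let $\sD_e(R)$ be the space of formal Laurent series in $\hbar^{1/e}$ over $R$, with the usual composition law of symbols,
\[
a\star b=\sum_{n\geq0}\frac{\hbar^n}{n!}\,(\partial_2^na)(\partial_1^nb).
\]
Here the derivations act on coefficients. This product is associative: either bracketing of $a\star b\star c$ is obtained by applying
\[
\exp\hbar(\partial_2\otimes\partial_1\otimes1+\partial_2\otimes1\otimes\partial_1+1\otimes\partial_2\otimes\partial_1)
\]
to $a\otimes b\otimes c$ and multiplying out. Set $\sD(R)=\bigcup_e\sD_e(R)$. The powers of $\hbar$ are central, and so are the elements of $R$ killed by both derivations. Matrix products and evaluations of NC polynomials over $\sD(R)$ always refer to $\star$.

We will use the following \emph{substitution principle}, which is immediate from the formula for $\star$. If $\psi:R\to R'[[\hbar^{1/e}]]$ is a homomorphism of commutative rings commuting with the derivations, then $\sum a_s\hbar^s\mapsto\sum\psi(a_s)\hbar^s$ is a homomorphism $\sD(R)\to\sD(R')$.

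For $a\neq0$, let $\nu(a)$ be the least exponent in $a$, let $\lc(a)\in R$ be the corresponding coefficient, and let $\ltm(a)=\lc(a)\hbar^{\nu(a)}$. We put $\nu(0)=\infty$. Suppose that $R=K$ is a field. Then $\ltm(a\star b)=\ltm(a)\ltm(b)$, with the commutative product on the right. In particular $a\star\ltm(a)^{-1}=1-b$ with $\nu(b)>0$, and $1-b$ is inverted by a geometric series. Thus $\sD_e(K)$ and $\sD(K)$ are skew fields.

Since $\ltm$ takes values in the abelian group $K^\times\hbar^\Q$, we can compose it with the Dieudonn\'e determinant. This gives a homomorphism
\[
\Det:\mathrm{GL}_\ell(\sD(K))\longrightarrow K^\times\hbar^\Q,
\]
which is compatible with embeddings of differential fields.

\begin{lem}\label{small}
Let $M\in\sD(K)^{\ell\times\ell}$.
\begin{itemize}
\item[(i)] If all entries of $M$ have $\nu>0$, then $I+M$ is invertible and $\Det(I+M)=1$.
\item[(ii)] If $M$ is invertible and its entries have $\nu\geq0$, then the entries of $M^{-1}$ have $\nu\geq-\nu(\Det M)$.
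\end{itemize}
\end{lem}
\begin{proof}
In (i), the upper left entry of $I+M$ has leading term $1$, and its Schur complement is again of the same form. Use induction on $\ell$. In (ii), pivot repeatedly on an entry of least valuation. This diagonalizes $M$ by elementary operations over the ring $\{\nu\geq0\}$. The diagonal entries have non-negative valuations with sum $\nu(\Det M)$.
\end{proof}

Computing a Dieudonn\'e determinant requires division. The next lemma says that the denominators cancel in the leading term. For pseudo-differential operators with holomorphic symbols this is due to Sato and Kashiwara \cite{SK}.

\begin{lem}\label{regular}
If a square matrix $M$ over $\sD(K\{y\})$ is invertible over $\sD(K^\sharp)$, then $\Det M\in K\{y\}\,\hbar^\Q$.
\end{lem}
\begin{proof}
Let $\pi$ be a prime element of $K\{y\}$, and let $\mathcal O$ be the localization at $(\pi)$. This is a discrete valuation ring, and it is stable under the derivations by the quotient rule. Choose $e$ so that $M$ has entries in $\sD_e(\mathcal O)$. For a non-zero element $a$ of this ring, let $N(a)\geq0$ be the order of $\lc(a)$ at $\pi$.

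We claim that $N$ is a Euclidean function. Let $a,b\neq0$. If $N(a)\geq N(b)$, then $c=\ltm(a)/\ltm(b)$ lies in $\sD_e(\mathcal O)$, and $\nu(a-c\star b)\geq\nu(a)+1/e$. Replace $a$ by $a-c\star b$ and repeat. If the process stops, the remainder is zero or has $N<N(b)$. If it does not stop, the monomials $c$ sum to a Laurent series and the remainder is zero. This proves the claim.

Euclid's algorithm now makes $M$ triangular by elementary row operations over $\sD_e(\mathcal O)$. Hence $\Det M\in\mathcal O\hbar^\Q$. The intersection of the rings $\mathcal O$ over all primes $\pi$ is $K\{y\}$.
\end{proof}

\section{Newton polygons of linear pencils}\label{sec:newton}

We begin with a substitute for the characteristic polynomial. The indeterminate $\zeta$ is always central.

\begin{lem}\label{charpoly}
Let $\sE$ be a skew field and $T\in\sE^{\ell\times\ell}$. There is $p\in\sE[\zeta]$, of degree at most $\ell$ and with $p(0)=1$, which has the following property. For each central element $\alpha$ of a skew field containing $\sE$, the matrix $I-\alpha T$ is invertible if and only if $p(\alpha)\neq0$, and then $p(\alpha)$ represents its Dieudonn\'e determinant. If $T$ is not nilpotent, then $p\neq1$.
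\end{lem}
\begin{proof}
Take a cyclic subspace for $T$, pass to the quotient, and repeat. This shows that $T$ is similar to a block triangular matrix whose diagonal blocks are companion matrices. Let $C$ be such a block, with ones below the diagonal and last column $(b_0,\dots,b_{m-1})$. In $I-\alpha C$, add $\alpha$ times each row to the next one, starting from the top. The result is triangular, with diagonal
\[
1,\ \dots,\ 1,\ 1-b_{m-1}\alpha-\dots-b_0\alpha^m.
\]
Let $p$ be the product of the polynomials $1-b_{m-1}\zeta-\dots-b_0\zeta^m$ over all blocks. If $p=1$, then all the $b_i$ vanish and $T$ is nilpotent.
\end{proof}

Now let $K$ be a differential field. We think of $z+\hbar^sy$ as a generic point at distance $\hbar^s$ from $z$.

\begin{lem}\label{polygon}
Let $L=L(0)-\Lambda$ be an $\ell\times\ell$ pencil over $\sD_e(K)$, and let $z\in\sD_e(K)^d$ be such that $L(z)$ is invertible. There are $\nu_0,\dots,\nu_\ell\in\frac1e\Z\cup\{\infty\}$, with $\nu_0=\nu(\Det L(z))$, such that the following hold for every $s\in\Q$.
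\begin{itemize}
\item[(i)] The matrix $L(z+\hbar^sy)$ is invertible over $\sD(K^\sharp)$, and
\[
\Det L(z+\hbar^sy)=\Phi_{z,s}\,\hbar^{w_z(s)},\qquad \Phi_{z,s}\in K\{y\},\quad w_z(s)=\min_j\,(\nu_j+js).
\]
\item[(ii)] The component of degree $j$ of $\Phi_{z,s}$ is non-zero if and only if $\nu_j+js=w_z(s)$.
\end{itemize}
If $L(z)^{-1}\Lambda(y)$ is not nilpotent, then $w_z$ is not constant.
\end{lem}
\begin{proof}
The matrix $T=L(z)^{-1}\Lambda(y)$ has entries in $\sD_e(K^\sharp)$, and $L(z+\alpha y)=L(z)(I-\alpha T)$ for central $\alpha$. Take $p$ from Lemma \ref{charpoly}, write $(\Det L(z))\star p=\sum c_j\zeta^j$, and put $\nu_j=\nu(c_j)$. If $T$ is not nilpotent, then $\nu_j<\infty$ for some $j\geq1$, which is the last assertion.

Fix $s$, and let $J$ be the set of $j$ with $\nu_j+js=w_z(s)$. For all but finitely many $\lambda\in\Q^\times$, the sum $\sum_{j\in J}\lc(c_j)\lambda^j$ is non-zero. For these $\lambda$, the matrix $L(z+\lambda\hbar^sy)$ is invertible and
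\[
\Det L(z+\lambda\hbar^sy)=\hbar^{w_z(s)}\sum_{j\in J}\lc(c_j)\lambda^j .
\]
This matrix is the image of $L(z+\hbar^sy)$ under the automorphism $y\mapsto\lambda y$. Hence $L(z+\hbar^sy)$ is invertible, and its determinant has the form $\Phi\,\hbar^{w_z(s)}$. By Lemma \ref{regular}, $\Phi\in K\{y\}$. Moreover,
\[
\Phi(\lambda y)=\sum_{j\in J}\lc(c_j)\lambda^j
\]
for infinitely many $\lambda$. Comparing coefficients of powers of $\lambda$ gives (ii).
\end{proof}

The function $w_z$ is concave, non-decreasing and piecewise linear, and it equals $\nu(\Det L(z))$ for large $s$. By (ii), its left slope at $s$ is the degree of $\Phi_{z,s}$. Its right slope at $s$ is the lowest degree occurring in $\Phi_{z,s}$.

\begin{prop}\label{newton}
Let $K$ be a closed differential field and let $L=L(0)-\Lambda$ be a pencil over $\sD(K)$ with $L(0)$ invertible. Suppose that $L(0)^{-1}\Lambda(x)$ is not nilpotent for some $x\in\sD(K)^d$. Then $L(z)$ is singular for some $z\in\sD(K)^d$.
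\end{prop}
\begin{proof}
Multiplying $x$ by a power of $\hbar$, we may assume that $\nu(x_j)\geq0$ for all $j$. The substitution $y\mapsto x$ then gives a homomorphism $\sD(K\{y\})\to\sD(K)$ fixing $\sD(K)$. So $L(0)^{-1}\Lambda(y)$ is not nilpotent, and $w_0$ is not constant.

Assume, for a contradiction, that $L(z)$ is invertible for every $z\in\sD(K)^d$. We construct points $z_0=0,z_1,z_2,\dots$ for which $w_{z_i}$ is not constant.

Given $z_i$, let $s_i\in\Q$ be the last corner of $w_{z_i}$, so that $w_{z_i}(s_i)=\nu(\Det L(z_i))$. The right slope there is zero and the left slope is positive. Hence $\Phi_i:=\Phi_{z_i,s_i}$ has a non-zero constant term and has degree $m_i\geq1$. Since $K$ is closed, $\Phi_i$ has a zero $a_i\in K^d$. Put
\[
z_{i+1}=z_i+\hbar^{s_i}a_i .
\]
The automorphism $y\mapsto a_i+y$ shows that
\[
w_{z_{i+1}}(s_i)=w_{z_i}(s_i),\qquad \Phi_{z_{i+1},s_i}(y)=\Phi_i(a_i+y).
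\]
Let $\mu_i$ be the lowest degree occurring in $\Phi_i(a_i+y)$. Then $1\leq\mu_i\leq m_i$, and $\mu_i$ is the right slope of $w_{z_{i+1}}$ at $s_i$. So $w_{z_{i+1}}$ is not constant, and by concavity
\begin{equation}\label{progress}
s_{i+1}>s_i,\qquad m_{i+1}\leq\mu_i\leq m_i,\qquad \nu(\Det L(z_{i+1}))>\nu(\Det L(z_i)).
\end{equation}

We claim that the $s_i$ have a common denominator. By \eqref{progress} there are $i_0$ and $m\geq1$ with $m_i=\mu_i=m$ for $i\geq i_0$. For these $i$, the polynomial $H(y)=\Phi_i(a_i+y)$ is homogeneous of degree $m$. Therefore
\[
\Phi_i(\lambda a_i)=H((\lambda-1)a_i)=(1-\lambda)^mH(-a_i)=(1-\lambda)^m\Phi_i(0),\qquad\lambda\in\Q.
\]
The coefficient of $\lambda$ on the right is $-m\Phi_i(0)\neq0$. So $\Phi_i$ has a non-zero component of degree one, as well as one of degree zero. Suppose that $L$ and $z_i$ are defined over $\sD_e(K)$. Lemma \ref{polygon}(ii), applied at $z_i$, then gives $s_i=\nu_0-\nu_1\in\frac1e\Z$. Hence $z_{i+1}$ is also defined over $\sD_e(K)$. The claim follows by induction from $i_0$.

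It follows that $s_i\to\infty$, and that $z=\sum_i\hbar^{s_i}a_i$ belongs to $\sD_e(K)^d$ for some $e$. By assumption $L(z)$ is invertible. For large $i$, all entries of $L(z)^{-1}L(z_i)-I$ have positive valuation. Then $\Det L(z_i)=\Det L(z)$ by Lemma \ref{small}(i), and this contradicts \eqref{progress}.
\end{proof}

\begin{thm}\label{closed}
Let $k$ be a field of characteristic zero and let $K$ be a closed differential field containing $k(u,v)$. Then $\sD(K)$ is matricially closed. If $k$ is countable, then $\sD(K)$ has a countable matricially closed skew subfield containing $k$.
\end{thm}
\begin{proof}
Let $\sA\subseteq\sD(K)$ be a skew subfield containing $k$, $u$ and $\hbar^{-1}v$, with the following property: every pencil with coefficients in $\sA$ which has a singular point over $\sD(K)$ has one over $\sA$. We may take $\sA=\sD(K)$. If $k$ is countable, we obtain a countable such $\sA$ as an increasing union, by adjoining at each stage one singular point for each of the countably many relevant pencils. We show that any such $\sA$ is matricially closed.

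The commutator of $\hbar^{-1}v$ and $u$ is $1$. In characteristic zero this is impossible in a finite-dimensional algebra, so $\sA$ is infinite-dimensional over its centre. By (F1) it suffices to consider an $\ell\times\ell$ pencil $L$ which is not invertible over $\sA\langle\fz\rangle$. If $L(0)$ is singular, we are done. Otherwise $(L(0)^{-1}\Lambda)^\ell\neq0$ by (F2), and so $(L(0)^{-1}\Lambda(x))^\ell\neq0$ for some $x\in\sA^d$ by (F3). A nilpotent $\ell\times\ell$ matrix over a skew field has vanishing $\ell$-th power, so Proposition \ref{newton} applies. Thus $L$ has a singular point over $\sD(K)$, and hence over $\sA$.
\end{proof}

\section{Matrix and operator models}\label{sec:models}

Let $K$ be a differential field, let $\F\supseteq\C$ be a field, and let $\iota:K\to\F$ be any embedding of fields. Define
\begin{equation}\label{taylor}
\Theta\Big(\sum_sa_s\hbar^s\Big)=\sum_s\sum_{i,j\geq0}\frac{\iota(\partial_1^i\partial_2^ja_s)}{i!\,j!}\;Q^iP^j\,\hbar^{s+(i+j)/2}.
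\end{equation}
Only finitely many terms contribute to each power of $\hbar$.

\begin{lem}\label{theta}
The map $\Theta:\sD_e(K)\to(\F\otimes_\C\W)((\hbar^{1/2e}))$ is a unital ring homomorphism.
\end{lem}
\begin{proof}
By the Leibniz rule, the Taylor map $a\mapsto\sum\iota(\partial_1^i\partial_2^ja)u^iv^j/(i!\,j!)$ is a homomorphism of differential rings $K\to\F[[u,v]]$. It induces a homomorphism $\sD_e(K)\to\sD_e(\F[[u,v]])$. We obtain $\Theta$ by following this with $u^iv^j\mapsto\hbar^{(i+j)/2}Q^iP^j$. The latter map is multiplicative on monomials, by the identity
\[
P^jQ^i=\sum_nn!\binom jn\binom inQ^{i-n}P^{j-n}.
\]
The product $\star$ is homogeneous when $u,v,\hbar$ have weights $\frac12,\frac12,1$. So multiplicativity for series can be checked one weight at a time, where all sums are finite.
\end{proof}

For the rest of this section, $k\subseteq\C$ is a countable field and $K\supseteq k(u,v)$ is a countable closed differential field. The field $\C$ is algebraically closed and has infinite transcendence degree over $k$. So we can take $\F=\C$ and choose $\iota$ to be the identity on $k$. Then $\Theta$ is $k$-linear.

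\subsection{Truncation to matrices}

\begin{lem}\label{truncate}
Fix $e$ and put $n_N=N(N+1)/2$. There are unital $k$-linear maps $\kappa_N:\sD_e(K)\to\C^{n_N\times n_N}$ such that, for each fixed $a$ and $b$,
\[
\rank\big(\kappa_N(a\star b)-\kappa_N(a)\kappa_N(b)\big)=O(N).
\]
\end{lem}
\begin{proof}
Write $t=\hbar^{1/2e}$. Let $\W((t))$ act on $\C[x]((t))$, with $Q$ as multiplication by $x$ and $P$ as $d/dx$. Let $V$ be the span of the monomials $t^mx^q$ with $0\leq q\leq m<N$, so that $\dim V=n_N$. Let $\pi$ be the projection onto $V$ which discards all other monomials. Put $\kappa_N(a)=\pi\Theta(a)|_V$. Then
\[
\kappa_N(a\star b)-\kappa_N(a)\kappa_N(b)=\pi\Theta(a)(1-\pi)\Theta(b)|_V .
\]
By \eqref{taylor} there is an integer $c\geq0$ such that each monomial $t^mQ^iP^j$ in $\Theta(a)$ or $\Theta(b)$ has $m\geq i-c$. Hence the elements of $\Theta(b)V$ involve only monomials $t^mx^q$ with $0\leq q\leq m+c$. The map $1-\pi$ removes those lying in $V$, and $\pi\Theta(a)$ kills the part with $m\geq N+c$. The number of remaining monomials is $n_{N+2c}-n_N=c(2N+2c+1)$, and this bounds the rank.
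\end{proof}

By induction on the length of words, any fixed polynomial relation over $k$ among matrices over $\sD_e(K)$ holds up to rank $O(N)$ after applying $\kappa_N$ entrywise.

\subsection{Summation to operators}

We have no bounds on the coefficients of our series. We therefore replace $\hbar$ by an injective operator whose powers decay sufficiently fast.

\begin{lem}\label{decay}
Let $0<\epsilon_n\leq1$ for $n\geq1$. There is a homomorphism $s\mapsto h_s$ from $\Q$ to the invertible elements of $\wt\fR$ such that $\|h_s\|\leq\epsilon_n$ whenever $s\geq2^n$.
\end{lem}
\begin{proof}
Let $\Omega=[0,1)^\N$ with product Lebesgue measure, and let $\Q$ act by $(s\cdot\omega)_n=\omega_n+2^{-n}s$ modulo $1$. Define
\[
c_s(\omega)=\prod_{n\geq1}\epsilon_n^{\lfloor\omega_n+2^{-n}s\rfloor}.
\]
The $n$-th exponent is non-zero with probability at most $2^{-n}|s|$. By the Borel--Cantelli lemma, almost surely only finitely many factors differ from $1$. Directly from the definition, $c_{s+s'}(\omega)=c_s(s'\cdot\omega)\,c_{s'}(\omega)$. If $s\geq2^n$, then all exponents are non-negative and the $n$-th is positive, so $c_s\leq\epsilon_n$.

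Let $U_s$ be the canonical unitaries of $L^\infty(\Omega)\rtimes\Q$, with $(U_s^*\phi U_s)(\omega)=\phi(s\cdot\omega)$. The affiliated operators $h_s=U_sc_s$ satisfy $h_0=1$ and $h_sh_{s'}=h_{s+s'}$, and they have the required norms. The crossed product is finite and injective with separable predual, so it has a trace-preserving embedding in $\fR$ \cite{Con}.
\end{proof}

\begin{lem}\label{summation}
Let $\fN$ be a finite von Neumann algebra with a faithful normal tracial state. Let $\mathscr S$ be a countable unital subring of $\bigcup_e\wt\fN((\hbar^{1/e}))$. For a suitable choice of $(h_s)$, the series $\sum a_s\otimes h_s$ converges in measure for each $\sum a_s\hbar^s\in\mathscr S$, and this defines a unital ring homomorphism $\mathscr S\to\wt{\fN\vt\fR}$.
\end{lem}
\begin{proof}
Enumerate the pairs $(a,b)\in\mathscr S^2$. For each pair and each $n$, only finitely many products $a_sb_{s'}$ with $s+s'<2^{n+1}$ are non-zero. Since $|\epsilon x|_0\to0$ as $\epsilon\to0$, we can choose $\epsilon_n\in(0,1]$ so that
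\[
\sum_{2^n\leq s+s'<2^{n+1}}|\epsilon_na_sb_{s'}|_0\leq2^{-n}
\]
for each of the first $n$ pairs. Take $(h_s)$ from Lemma \ref{decay}. If $\|h\|\leq\epsilon$, then $|x\otimes h|_0\leq|\epsilon x|_0$. Consequently, for every pair,
\[
\sum_{s,s'}|a_sb_{s'}\otimes h_{s+s'}|_0<\infty .
\]
Taking $b=1$ gives convergence, and additivity is clear. Multiplication is jointly continuous in measure, so the product of the sums of $a$ and $b$ is $\sum_{s,s'}a_sb_{s'}\otimes h_{s+s'}$. The last estimate allows us to group these terms according to $s+s'$, and this gives the sum of $ab$.
\end{proof}

\begin{thm}\label{main2}
Let $k\subseteq\C$ be a countable field and let $\fM$ be of type $\mathrm{II}_1$. Then $\wt\fM$ has a unital $k$-subalgebra which is a matricially closed skew field.
\end{thm}
\begin{proof}
Let $\sA\subseteq\sD(K)$ be the countable skew field of Theorem \ref{closed}. Since $\W\subseteq\wt\fR$, Lemma \ref{summation} applies to $\Theta(\sA)$. It gives a unital $k$-algebra homomorphism
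\[
\sA\longrightarrow\wt{\fR\vt\fR}\cong\wt\fR\subseteq\wt\fM .
\]
This is injective because $\sA$ is a skew field.
\end{proof}

\begin{thm}\label{main1}
Let $A\in\fp^{\ell\times\ell}$ and let $\fM$ be of type $\mathrm{II}_1$. The following are equivalent.
\begin{itemize}
\item[(i)] $A$ is not invertible over $\fp$.
\item[(ii)] There is $\Xi\in\wt\fM^d$ with $\rank A(\Xi)\leq\ell-1$.
\item[(iii)] There is $C>0$ such that for every $n$, some $X\in(\C^{n\times n})^d$ satisfies $\dim\ker A(X)\geq n-C\sqrt n$.
\end{itemize}
\end{thm}
\begin{proof}
All evaluations of an invertible matrix are invertible, so each of (ii) and (iii) implies (i).

Assume (i). Let $k$ be the field generated by the coefficients of $A$, and let $\sA\subseteq\sD(K)$ be as above. By Subsection \ref{ss:skew}, $A$ is not invertible over $\sA\langle\fz\rangle$. So there are $z\in\sA^d$ and a non-zero column $\xi\in\sA^\ell$ with $A(z)\xi=0$. Multiplying $\xi$ on the right, we may assume that one of its entries is $1$.

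Let $\Xi$ be the image of $z$ under the embedding $\sA\hookrightarrow\wt\fM$. The image of $\xi$ is a column of rank one which is annihilated by $A(\Xi)$. This proves (ii).

Next choose $e$ so that $z$ and $\xi$ are defined over $\sD_e(K)$, and put $X=\kappa_N(z)$. The map $\kappa_N(\xi):\C^{n_N}\to\C^{\ell n_N}$ is injective, as one of its blocks is the identity. By Lemma \ref{truncate}, the rank of $A(X)\kappa_N(\xi)$ is $O(N)$. Hence $\dim\ker A(X)\geq n_N-O(N)$. For general $n$, choose $N$ with $n_N\leq n\leq n_N+N$, and add a zero direct summand to $X$. Since $N\leq\sqrt{2n}$, this proves (iii).
\end{proof}

\section{Values of NC polynomials}\label{sec:values}

In this section $f\in\fp$ is non-constant. We write $J_j(\lambda)$ for the $j\times j$ Jordan block with $\lambda$ on the diagonal and ones below it.

\begin{lem}\label{jordan}
Let $k\subseteq\C$ be a field containing $\lambda$ and the coefficients of $f$, and let $\sA$ be a matricially closed skew field with $k$ in its centre. For each $j\geq1$ there are $m\geq1$ and $Y\in(\sA^{jm\times jm})^d$ with $f(Y)=J_j(\lambda)\otimes I_m$.
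\end{lem}
\begin{proof}
Replacing $f$ by $f-\lambda$, we may assume that $\lambda=0$. Choose $z,z'\in\sA^d$ with $f(z)=0$ and $f(z')=1$. In $\sA[\zeta]$ we then have
\[
f(z+\zeta(z'-z))=\zeta^mg(\zeta),\qquad m\geq1,\quad g(0)\neq0 .
\]
Substitute $S=J_{jm}(0)$ for $\zeta$. The matrix $g(S)$ is invertible and commutes with $S$. So the $i$-th power of $S^mg(S)$ has rank $m(j-i)$ for $0\leq i\leq j$. Over a skew field, as over a field, the ranks of the powers determine a nilpotent matrix up to similarity. Thus $S^mg(S)$ is similar to $J_j(0)\otimes I_m$, and a conjugate of $zI+S(z'-z)$ is the required tuple.
\end{proof}

\begin{thm}\label{values1}
As $n\to\infty$, we have $\max_{T\in\C^{n\times n}}\min_{X\in(\C^{n\times n})^d}\rank(f(X)-T)=o(n)$.
\end{thm}
\begin{proof}
Fix $q\in\N$. Let $E_{j,m}$ be the set of $\lambda\in\C$ for which some tuple $X$ of $jm\times jm$ matrices satisfies
\[
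\rank\big(f(X)-J_j(\lambda)\otimes I_m\big)\leq jm/q .
\]
Given $\lambda$, apply $\kappa_N$ to the tuple of Lemma \ref{jordan}, with $k\ni\lambda$ and $N$ large. This shows that $\bigcup_mE_{j,m}=\C$. Each $E_{j,m}$ is constructible by Chevalley's theorem, hence finite or cofinite. Also $E_{j,m}\subseteq E_{j,m'}$ when $m$ divides $m'$. Since $\C$ is uncountable, some $E_{j,m}$ is cofinite, and therefore some $E_{j,m}$ equals $\C$. Fix one $m$ such that $E_{j,m}=\C$ for all $j\leq q$.

Now let $T\in\C^{n\times n}$. We may assume that $T$ is the direct sum of the companion matrices of its invariant factors. There are at most $n/q$ blocks of size greater than $q$. By changing their last columns, we turn their direct sum into a single nilpotent Jordan block. By changing at most $n/q$ further entries, we cut this into blocks of size at most $q$. The remaining invariant factors all divide one polynomial of degree at most $q$.

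Thus, up to similarity and an error of rank $2n/q$, the matrix $T$ is a direct sum of Jordan blocks of size at most $q$, with at most $q+1$ distinct eigenvalues. Collect equal blocks in groups of $m$. On each complete group we use the tuple provided by $E_{j,m}=\C$. The blocks left over have total size at most $q^2(q+1)m$, and on them we take $X=0$. Altogether,
\[
\rank(f(X)-T)\leq 3n/q+q^2(q+1)m .
\]
This bound is independent of $T$, and $q$ was arbitrary.
\end{proof}

For operators we need a version of the Jordan decomposition. Fix $T\in\wt\fM$. Call $E\in\wt\fM$ a \emph{Jordan idempotent} if $E=VW$, where $V\in\wt\fM^{1\times j}$ and $W\in\wt\fM^{j\times1}$ satisfy
\begin{equation}\label{VW}
V=Vp,\quad W=pW,\quad WV=pI_j,\quad TV=VJ_j(\lambda),\quad WT=J_j(\lambda)W
\end{equation}
for some $j\geq1$, some $\lambda\in\C$ and some projection $p\neq0$. Such an $E$ is a non-zero idempotent commuting with $T$.

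\begin{lem}\label{decompose}
There is a finite or countable family of pairwise orthogonal idempotents $E_0,E_1,\dots$ in $\wt\fM$, commuting with $T$ and summing to $1$ in measure, with the following properties. For $i\geq1$, $E_i$ is a Jordan idempotent. For every $\lambda\in\C$, the element $(T-\lambda)E_0$ is invertible in $E_0\wt\fM E_0$.
\end{lem}
\begin{proof}
Take a maximal family $(E_i)_{i\geq1}$ of pairwise orthogonal Jordan idempotents. Their ranks sum to at most one, so the family is countable and its sum converges in measure. Put $E_0=1-\sum_{i\geq1}E_i$. Suppose that $N=(T-\lambda)E_0+(1-E_0)$ is not invertible for some $\lambda$.

Let $r_j=\rank N^j$, and let $v_j$ and $w_j$ be the kernel projections of $N^j$ and $(N^j)^*$. The element $N^{j-1}v_j$ has rank $r_{j-1}-r_j$. If $w_jN^{j-1}v_j=0$, then $N^{j-1}v_j=N^jx$ for some $x$, and necessarily $x=v_{j+1}x$. This gives $r_{j-1}-r_j\leq r_j-r_{j+1}$. Since $r_0-r_1>0$ and the $r_j$ are non-negative, this cannot happen for all $j$.

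So $g=w_jN^{j-1}v_j\neq0$ for some $j$. Let $g^+$ be its partial inverse, and put $p=g^+g$, $v=v_jp$ and $w=g^+w_j$. Then $N^jv=0$, $wN^j=0$ and $wN^{j-1}v=p$. The first two relations imply $v=E_0v$ and $w=wE_0$. Define a row and a column by
\[
V=(v,Nv,\dots,N^{j-1}v),\qquad W_0=(wN^{j-1},\dots,wN,w)^{\mathrm t}.
\]
They satisfy $TV=VJ_j(\lambda)$ and $W_0T=J_j(\lambda)W_0$. The matrix $W_0V$ commutes with $J_j(\lambda)$ and is triangular with $p$ on the diagonal, so it is invertible over $p\wt\fM p$. Hence $V$ and $W=(W_0V)^{-1}W_0$ satisfy \eqref{VW}. The Jordan idempotent $VW$ lies in $E_0\wt\fM E_0$, contradicting maximality.
\end{proof}

\begin{thm}\label{values2}
For every $T\in\wt\fM$ there is $\Xi\in(\wt{\fM\vt\fR})^d$ with $f(\Xi)=T\otimes1$.
\end{thm}
\begin{proof}
Identify $\wt\fM$ with $\wt\fM\otimes1$. It suffices to solve $f(\Xi^{(i)})=TE_i$ in each corner $E_i(\wt{\fM\vt\fR})E_i$, regarded as an algebra with unit $E_i$. Indeed, the ranks of the $E_i$ are summable, so $\Xi=\sum_i\Xi^{(i)}$ then converges in measure and solves the equation.

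Let $i\geq1$, and write $E_i=VW$ as in \eqref{VW}. We have $\C^{m\times m}\otimes\fR\cong\fR$. So Lemma \ref{jordan} and Theorem \ref{main2} give $Y\in(\wt\fR^{j\times j})^d$ with $f(Y)=J_j(\lambda)$. The map $B\mapsto V(1\otimes B)W$ is a unital homomorphism from $\wt\fR^{j\times j}$ to the corner, and it sends $J_j(\lambda)$ to $TE_i$. The image of $Y$ is a solution.

It remains to treat $E_0$, which we may assume non-zero. Let $\sigma$ be an indeterminate. By Lemma \ref{decompose}, $\sigma\mapsto TE_0$ extends to a unital homomorphism $\C(\sigma)\to E_0\wt\fM E_0$. Let $k$ be the field generated by the coefficients of $f$. By Theorem \ref{closed} over $k(\sigma)$, there are a countable differential field $K$ and $z\in\sD(K)^d$ with $f(z)=\sigma$.

Embed $K$, over $k(\sigma)$, in an algebraic closure of $\C(\sigma)$. Its image lies in the union $\F$ of a tower of finite extensions $\C(\sigma)=\F_0\subseteq\F_1\subseteq\cdots$. Put $d_n=[\F_{n+1}:\F_n]$. The regular representation $\F_{n+1}\to\F_n^{d_n\times d_n}$ sends each $a\in\F_n$ to $aI$. These representations therefore combine to give a homomorphism of $\C(\sigma)$-algebras
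\[
\F\longrightarrow\C(\sigma)\otimes_\C\bigotimes_n\C^{d_n\times d_n}\subseteq\C(\sigma)\otimes_\C\fR,
\]
where the tensor products are algebraic. Put $\fN=\fM\vt\fR\vt\fR$. We obtain a unital homomorphism $\F\otimes_\C\W\to E_0\wt\fN E_0$ which sends $\sigma$ to $TE_0$. By Lemma \ref{theta}, the image of $\Theta(z)$ is a solution in Laurent series over $E_0\wt\fN E_0$. Apply Lemma \ref{summation} to the ring generated by these series and the constants $k$, $E_0$ and $T$. This gives a solution in $E_0(\wt{\fN\vt\fR})E_0$. Finally, $\fR\vt\fR\vt\fR\cong\fR$.
\end{proof}

\section{Application to $\mathscr M_d(r)$}\label{sec:mero}

For $0<r\leq\infty$, let $\mathscr O_d(r)$ be the ring of free power series with radius of convergence at least $r$ for the row norm. By \cite[Theorem 4.3]{AMS} it is a semifir, and $\mathscr M_d(r)$ denotes its universal skew field of fractions. Recall that a square matrix is \emph{full} if it does not factor through a free module of smaller rank. By \cite[Lemma 5.8]{AMS}, a full matrix over $\mathscr O_d(r)$ is invertible at some matrix point of the row ball of radius $r$. A homomorphism from $\mathscr O_d(r)$ to a skew field extends to $\mathscr M_d(r)$ provided that it makes every full matrix invertible \cite{Cohn2}.

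\begin{thm}
The skew field $\mathscr M_d(r)$ embeds in a matricially closed skew field. In particular, every square matrix of NC meromorphic functions has a singular eigenvalue in this extension.
\end{thm}
\begin{proof}
Put $K=\C(u,v)$ and $\sE=\sD(K^\sharp)$. Evaluation at $\hbar y$ is a homomorphism $\mathscr O_d(r)\to\sE$. We show that it makes every full matrix invertible. The theorem then follows from Theorem \ref{closed}, applied to a closed extension of $K^\sharp$.

\emph{Step 1: a full matrix $A$ over $\fp$ is invertible at $y$.} Such a matrix is invertible at some complex matrix point, so it remains full over $\sD(K)\langle\fz\rangle$. The skew field $\sD(K)$ is infinite-dimensional over its infinite centre. By the specialization lemma \cite[Section 6.2]{Cohn}, a full matrix of polynomials over such a skew field is invertible at one of its points. So $A(z)$ is invertible for some $z\in\sD(K)^d$. By (F1) we may now assume that $A$ is a pencil.

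Choose $s<\min_j\nu(z_j)$. The substitution $y\mapsto y+\hbar^{-s}z$ sends non-zero elements of $K\{y\}$ to units of $K^\sharp[[\hbar^{1/e}]]$, for a suitable $e$. So it induces an endomorphism of $\sE$. This endomorphism sends $A(\hbar^sy)$ to $A(z+\hbar^sy)$, which is invertible by Lemma \ref{polygon}. Hence $A(\hbar^sy)$ is invertible. By Lemma \ref{charpoly}, $A(\alpha y)$ is then invertible for all but finitely many central $\alpha$, and in particular for some $\alpha\in\Q^\times$. Rescaling $y$ completes Step 1.

The inner rank of a matrix over $\fp$ is the size of its largest full submatrix \cite{Cohn2}. Step 1 therefore gives
\begin{equation}\label{ranks}
\rank_\sE B(y)\geq\tfrac1n\rank B(X)
\end{equation}
for every matrix $B$ over $\fp$ and every $X\in(\C^{n\times n})^d$.

\emph{Step 2: if $H$ is full over $\mathscr O_d(r)$, then $H(\zeta y)$ is invertible over $\sE((\zeta))$.} Choose a matrix point $X$ at which $H$ is invertible. Then $\det H(\zeta X)$ vanishes to some finite order $c$ at $\zeta=0$. Let $H_m$ be the homogeneous components of $H$, with $H_m=0$ for $m<0$, and put $B_N=(H_{i-j})_{0\leq i,j<N}$. The matrix $B_N(X)$ represents $H(\zeta X)$ modulo $\zeta^N$, so it has corank at most $c$. By \eqref{ranks}, the corank of $B_N(y)$ is bounded independently of $N$. If $H(\zeta y)$ were singular, it would annihilate a column $\xi$ over $\sE[[\zeta]]$ with $\xi(0)\neq0$. The columns $\xi,\zeta\xi,\dots,\zeta^{N-1}\xi$ would then give $N$ independent vectors in the kernel of $B_N(y)$, a contradiction.

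\emph{Step 3: $H(\hbar y)$ is invertible.} For a non-zero element of $\sE((\zeta))$ with lowest term $b\zeta^j$, consider the number $\nu(b)+j$. This defines a homomorphism $\sE((\zeta))^\times\to\Q$. Let $\gamma$ be its value on the Dieudonn\'e determinant of $H(\zeta y)$. Put $G=H_0+\dots+H_N$, where $N>\gamma$ is so large that $H(\zeta y)^{-1}G(\zeta y)=I+O(\zeta)$. As in Lemma \ref{small}(i), the determinant of $G(\zeta y)$ has the same value $\gamma$.

Make $G(\zeta y)$ triangular by elementary row operations over the Euclidean ring $\sE[\zeta]$, and let $p(\zeta)=\sum b_j\zeta^j$ be the product of the diagonal entries. For all but finitely many $\lambda\in\Q^\times$,
\[
\nu(p(\lambda\hbar))=\min_j\,(\nu(b_j)+j)\leq\gamma .
\]
For such $\lambda$, the matrix $G(\lambda\hbar y)$ is invertible and $\nu(\Det G(\lambda\hbar y))\leq\gamma$. Rescaling $y$, we get the same conclusion for $\lambda=1$. By Lemma \ref{small}(ii), the entries of $G(\hbar y)^{-1}$ have $\nu\geq-\gamma$. The entries of $H(\hbar y)-G(\hbar y)$ have $\nu>N>\gamma$. So $H(\hbar y)$ is invertible by Lemma \ref{small}(i).
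\end{proof}

\section{Disclosure}
This paper was written by an AI system. No computer calculation enters the proofs.

\end{document}
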